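\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\g}{\mathfrak g}
\newcommand{\DD}{\mathbf D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\tP}{\tilde P}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

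\begin{document}

\title[Energy critical Yang--Mills on curved spacetimes]{Small energy regularity for the Yang--Mills equation on curved $(4+1)$-dimensional spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy critical hyperbolic Yang--Mills equation on an arbitrary smooth globally hyperbolic spacetime of dimension $4+1$. We prove that a singularity can form only if its backward light cone carries a universal amount of energy. On uniformly stationary spacetimes, smooth solutions of small energy are therefore global. The main step is a lossless endpoint Strichartz estimate for a variable coefficient half wave equation with a scale critical magnetic potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a compact Lie group whose Lie algebra $\g$ carries an invariant inner product. On the Minkowski space $\R\times\R^n$ the Yang--Mills equation is
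\[
\DD^\alpha F_{\alpha\beta}=0,\qquad \DD_\alpha=\p_\alpha+[A_\alpha,\cdot\,],\qquad F_{\alpha\beta}=\p_\alpha A_\beta-\p_\beta A_\alpha+[A_\alpha,A_\beta].
\]
It has a conserved energy, comparable to $\|F(t)\|_{L^2}^2$, which is scale invariant exactly when $n=4$. In this dimension Krieger and Tataru \cite{KT} proved that smooth solutions of small energy remain smooth for all time. Large solutions can blow up \cite{KSchT}, \cite{RR}.

Our subject is the same problem with variable coefficients. By \cite{BS}, any globally hyperbolic spacetime of dimension $4+1$ can be written as
\[
\R\times\Sigma,\qquad \mathbf g=e^{2\phi}\bigl(-dt^2+g(t)\bigr),
\]
where the time slices are Cauchy surfaces. Write the connection as $A_0dt+A$, set $E_j=F_{0j}$ and $\varrho=e^\phi\sqrt{\det g}$, and raise Latin indices with $g$. The equation becomes
\begin{equation}\label{ym}
\DD_0(\varrho E^j)=\DD_k(\varrho F^{kj}),\qquad \DD_j(\varrho E^j)=0 .
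\end{equation}
An initial data set is a pair $(A,E)$ which satisfies the second equation. The energy in a subset $S$ of a time slice is
\[
\cE(S)=\int_S\Bigl(\tfrac12\la E^j,E_j\ra+\tfrac14\la F^{jk},F_{jk}\ra\Bigr)\,d\mathrm{vol}_g .
\]
This is the integral of $\mathbf T(\mathbf n,\mathbf n)$ with respect to the induced metric, where $\mathbf T$ is the energy-momentum tensor and $\mathbf n$ is the future unit normal. We denote by $J^-(p)$ the causal past of $p$, and set $S_s(p)=J^-(p)\cap\{t=s\}$. Our main result is the following.

\begin{theorem}\label{main}
There is $\epsilon_0>0$, depending only on $\g$, with the following property. Given a smooth spacetime as above and a compact subset $\mathcal K$, there is $r_0>0$ so that if $p\in\mathcal K$ and $0<t(p)-s\le r_0$, then each smooth initial data set on $S_s(p)$ with
\[
\cE(S_s(p))\le\epsilon_0
\]
has a solution which is smooth in the closed cone $J^-(p)\cap\{t\ge s\}$, including its vertex.
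\end{theorem}

The point is that $r_0$ does not depend on the data. To describe the global consequences, fix smooth data on $\{t=0\}$, on any principal $G$-bundle. Let $\cD$ be the set of points $p$ with $t(p)\geq 0$ for which a smooth solution exists near $J^-(p)\cap\{t\ge0\}$. By the classical local theory $\cD$ is relatively open, contains $\{t=0\}$, and carries a unique solution in the temporal gauge $A_0=0$. We call $p$ a \emph{first singular point} if it is the only point of $J^-(p)\cap\{t\geq0\}$ outside $\cD$.

\begin{theorem}\label{global}
a) Either $\cD=\{t\ge0\}$ or there is a first singular point. At any such point $p$ we have
\[
\cE(S_s(p))\ge\epsilon_0\qquad\text{for all } s<t(p) \text{ close to } t(p).
\]
If $\Sigma$ is compact, there are only finitely many singular points at the first singular time.

b) Assume that there are a Killing field $X$ and a constant $c>0$ so that $X-c\mathbf n$ lies everywhere in the closed future cone. If $\int_{t=0}\mathbf T(X,\mathbf n)<c\epsilon_0$, then the solution is smooth on all of $\R\times\Sigma$.
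\end{theorem}

For instance, let $(\Sigma,g)$ be any complete Riemannian four-manifold. Then all smooth data of energy less than $\epsilon_0$ have global smooth solutions on $\R\times\Sigma$. No asymptotic flatness, nontrapping or bounded geometry is required.

In the subcritical dimension $3+1$, global regularity is due to Eardley and Moncrief \cite{EM}; see also Klainerman and Machedon \cite{KM}. It was extended to all globally hyperbolic spacetimes by Chru\'sciel and Shatah \cite{CS}. The scale critical theory on the Minkowski space was developed for $n\ge6$ by Rodnianski and Tao \cite{RT} (Maxwell--Klein--Gordon) and by Krieger and Sterbenz \cite{KS} (Yang--Mills). For $n=4$, after the subcritical work of Klainerman and Tataru \cite{KlT}, the corresponding results are those of Krieger, Sterbenz and Tataru \cite{KST} and of \cite{KT}. They led to the threshold theorem of Oh and Tataru \cite{OT2}.

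On curved backgrounds, the Strichartz estimates of Metcalfe and Tataru \cite{MT} give access to the critical problems for which such estimates suffice. In this way Lawrie \cite{Law} treated wave maps in dimension $4+1$. For wave maps in the energy critical dimension $2+1$, Gavrus, Jao and Tataru \cite{GJT} reached all subcritical exponents. For Yang--Mills fields in higher dimensions there are stability theorems for data which are small in high Sobolev norms, even with coupling to gravity; see \cite{Gh}, \cite{LOW}. We know of no earlier scale critical result for this equation on a general curved spacetime.

Theorem~\ref{main} does not follow from \cite{KT} by perturbation, however small the cone is. The metric changes the principal symbol, so a wave of frequency $\lambda$ follows the flat evolution only for a time which is a negative power of $\lambda$. The flat proofs also rely on null frame spaces, and on the trilinear cancellation found by Machedon and Sterbenz \cite{MS}. We use neither, so the argument below is new for the Minkowski metric as well. It has three ingredients.

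The first is a localized energy estimate in which the center may move arbitrarily with time, and in which all dyadic radii are summed. For waves of frequency $\lambda$ it reads
\begin{equation}\label{morrey}
\sum_{R\le1}R^{-2}\int\sup_x\int_{B(x,R)}|u_\lambda(t,y)|^2\,dy\,dt\ls\lambda\|u_\lambda(0)\|_{L^2}^2 .
\end{equation}
For a single $R$ this is a physical space relative of the improved Strichartz estimates in \cite{KlT}; compare also \cite{CN}. The sum is obtained by the method of Keel and Tao \cite{KeT}. It places $|x|^{-2}*|u_\lambda|^2$, and with it $A_0$, in $L^1L^\infty$.

The second is a normal form, in the sense of Shatah \cite{Sh}, for the interaction of the low frequency connection with a high frequency wave. It is built from the full connection, and not from its free part. The worst remainder turns out to act like the potential $|x|^{-2}*|J|$, where $J$ is a quadratic current, so it is controlled by \eqref{morrey}. This is what replaces the trilinear cancellation. All bilinear estimates are reduced to fixed time, where the variable metric is easy to handle.

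The third is a unitary parametrix for the resulting magnetic evolution. The need for such a renormalization was discovered in \cite{RT}. Ours is a product of operator exponentials ordered by time frequency, modeled on Tao's gauge for wave maps \cite{Tao}. Our function spaces are in the spirit of the $U^2$, $V^2$ spaces \cite{KoT}, which Candy and Herr \cite{CH} used to avoid null frames for flat wave maps.

We do not address scattering, rough data, or the optimal value of $\epsilon_0$. In contrast with \cite{MT}, we use a large finite number of derivatives of the metric.

Section~\ref{s:not} introduces the function spaces. In Section~\ref{s:red} we reduce both theorems to an a priori bound on the torus, Theorem~\ref{apriori}. Section~\ref{s:half} contains the half wave form of the equation and the estimates which need no null structure. Section~\ref{s:bil} contains the bilinear calculus. In Section~\ref{s:close} we state the estimate for the magnetic evolution, Proposition~\ref{linear}, and deduce Theorem~\ref{apriori}. The last two sections prove that proposition.

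\section{Notations}\label{s:not}

We work on $\TT^4=(\R/2\pi\mathbb Z)^4$, and also view functions on it as periodic functions on $\R^4$. A smooth pair $(\phi,g)$ on $[0,1]\times\TT^4$ is \emph{almost flat} if it lies in a small fixed $C^{N_0}$ neighborhood of $(0,\delta_{jk})$, with $N_0$ a large universal constant. Only finitely many derivatives of the metric are used, so all implicit constants depend only on $\g$. Time norms are taken over an interval $I$ with $|I|\le1$, whose left endpoint we call $0$. The letter $N$ denotes a large exponent.

Frequencies $\lambda,\mu,\nu\ge1$, radii $R$ and angles $\theta,\alpha$ are dyadic. The Littlewood--Paley projections $P_\lambda$ have symbols $p_\lambda(\xi)=p(|\xi|/\lambda)$ for $\lambda\geq2$. We set $u_\lambda=P_\lambda u$ and $\tP_\lambda=\sum_{\lambda/4\le\nu\le4\lambda}P_\nu$, with symbol $\tilde p_\lambda$. Define
\[
\|f\|_{L^q_R}=\sup_x\|f\|_{L^q(B(x,R))},\qquad \|f\|_M^2=\sum_{R\le1}R^{-2}\|f\|_{L^2_R}^2,
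\]
with balls in $\TT^4$. The kernel bounds for $P_\lambda$ give
\begin{equation}\label{bern}
\|P_\lambda f\|_{L^\infty}\ls\lambda^2\|f\|_{L^2_{1/\lambda}},\qquad \|P_\lambda f\|_M\ls\lambda\|f\|_{L^2},
\end{equation}
\begin{equation}\label{hh}
\|P_\lambda(fv)\|_{\mathcal X}\ls\lambda^2\|f\|_{L^2_{1/\lambda}}\|v\|_{\mathcal X},\qquad \mathcal X=L^2\ \text{ or }\ L^2_R,\quad R\gtrsim\lambda^{-1}.
\end{equation}

By $\Psi^k$ we denote any matrix valued operator in a bounded subset of $OPS^k_{1,0}$. In schematic formulas it may act on both a function and its conjugate. The operators $\Psi^0P_\nu$ are uniformly bounded in all of the above norms. Unless $\lambda\approx\nu$, the operator $P_\lambda\Psi^0P_\nu$ has size $\max(\lambda,\nu)^{-N}$. Terms with such a gain in their largest frequency are called \emph{negligible}. They satisfy all the bounds below and are usually omitted.

Let $h=|\xi|_g$, and set
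\[
H=(1-\p_jg^{jk}\p_k)^{1/2},\qquad L^\pm=\p_t\pm iH,\qquad L=L^+ .
\]
The operator $H$ is real, self-adjoint in $L^2(dx)$, and has principal symbol $h$. We denote by $U(t)$ the unitary evolution with $LU=0$ and $U(0)=1$. We write $v^+=v$ and $v^-=\bar v$, so that $L^\pm v^\pm=(Lv)^\pm$. The space of bounded operators on $L^2$ is $\cL$.

For a function $z$ on $I$ with values in a Banach space, let
\[
\|z\|_{\cA}=\|z\|_{L^\infty}+\sup_{\sigma>0}\sigma^{-1/2}\|z(\cdot+\sigma)-z\|_{L^2(I\cap(I-\sigma))}.
\]
This norm is submultiplicative. For $d>0$ we call $f$ a \emph{$d$-atom} if $f=\p_tb+e$ with
\[
d^{-1/2}\|f\|_{L^2}+d^{1/2}\|b\|_{L^2}+\|b\|_{L^\infty}+\|e\|_{L^1}\le1 .
\]
The space $\cN_0$ consists of $\ell^1$ sums of atoms, with any values of $d$, and of unit $L^1$ functions. For $L^2$ valued functions we define
\[
\|v\|_{S_\lambda}=\|U^*v\|_{\cA}+\lambda^{-1/2}\|v\|_{L^2M},\qquad \|f\|_{\cN}=\|U^*f\|_{\cN_0}.
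\]
Thus atoms in $\cN$ have the form $Lb+e$.

\begin{lemma}\label{atoms}
a) We have $\|z\|_{\cA}\ls\|z(0)\|+\|\p_tz\|_{\cN_0}$.

b) Let $|\cdot|_t$ be continuous seminorms so that $\int_I|z_0|_t^2\,dt\le\|z_0\|^2$ for all constant $z_0$. Then
\[
\Bigl(\int_I|z(t)|_t^2\,dt\Bigr)^{1/2}\ls\|z(0)\|+\|\p_tz\|_{\cN_0}.
\]

c) If $\|v\|_{S_\lambda}\le1$ and $d>0$, then $v=v'+v''$ with
\begin{gather*}
\|v'\|_{L^\infty L^2}+d^{-1}\|Lv'\|_{L^\infty L^2}+d^{-1/2}\|Lv'\|_{L^2L^2}+d^{1/2}\|v''\|_{L^2L^2}\ls1,\\
\|v'\|_{L^2L^2_R}\ls\lambda^{1/2}R+d^{-1/2}.
\end{gather*}
\end{lemma}

\begin{proof}
For $\p_tz\in L^1$, (a) and (b) follow from Minkowski's inequality. Hence it suffices to take $z=b$, with $\p_tb=f-e$ as in the definition of a $d$-atom. For (a), we use the bounds for $f$ and $e$ if $\sigma\le d^{-1}$, and the $L^2$ bound for $b$ otherwise. For (b), if $|I|\le d^{-1}$ then $\|\p_tb\|_{L^1}\ls1$. Otherwise we split $I$ into intervals $I_j$ of length about $d^{-1}$. On each of them the norm to be estimated is at most
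\[
\inf_{I_j}\|b\|+\|\p_tb\|_{L^1(I_j)}\ls d^{1/2}\|b\|_{L^2(I_j)}+d^{-1/2}\|f\|_{L^2(I_j)}+\|e\|_{L^1(I_j)},
\]
which is square summable. For (c), we extend $U^*v$ by zero, which preserves its $\cA$ norm up to a constant, and mollify it on the time scale $d^{-1}$ to obtain $U^*v'$. The last bound comes from $v'=v-v''$.
\end{proof}

\section{A reduction to the torus}\label{s:red}

Set $\dv A=\varrho^{-1}\p_j(\varrho A^j)$. The Coulomb gauge on $\TT^4$ is defined by
\begin{equation}\label{coul}
\dv A=0,\qquad \int A_0\,dx=0 .
\end{equation}
The rest of the paper, after this section, is devoted to the following bound.

\begin{theorem}\label{apriori}
There are $\epsilon_1,t_0>0$ so that the following holds. Let $(\phi,g)$ be almost flat and $|I|\le t_0$. Any smooth solution to \eqref{ym}, \eqref{coul} in $I\times\TT^4$ with $\|A(0)\|_{H^1}+\|(E,\nabla A_0)(0)\|_{L^2}\le\epsilon_1$ satisfies
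\[
\|(A,E)\|_{L^\infty(H^4\times H^3)}\ls\|(A,E)(0)\|_{H^4\times H^3}.
\]
\end{theorem}

To apply it we need to localize the data and to fix the gauge. The next two lemmas are variants of results in \cite{OT1} and \cite{U}. Let $\BB$ be the closed unit ball.

\begin{lemma}\label{extend}
Let $(\phi,g)$ be almost flat and $\epsilon\ll1$. After a smooth gauge change, any smooth initial data set on $\BB$ with energy at most $\epsilon^2$ extends to a smooth initial data set on $\TT^4$ with $\|A\|_{H^1}+\|E\|_{L^2}\ls\epsilon$.
\end{lemma}

\begin{proof}
By Uhlenbeck's theorem \cite{U}, a smooth connection on $\BB$ with small curvature in $L^2$ has a smooth gauge in which $\|A\|_{H^1}\ls\|F\|_{L^2}$. We extend this $A$ smoothly, with support in $\frac54\BB$ and with comparable norm.

The constraint $\p_je^j+[A_j,e^j]=0$ for $e^j=\varrho E^j$ does not involve the metric. It gives $\|e\|_{L^2}+\|\p_je^j\|_{L^{4/3}}\ls\epsilon$ in $\BB$. We view $e$ as a $3$-form and extend it to $\frac54\BB$ by Seeley's method \cite{See}, that is, as a rapidly convergent sum of cut off pullbacks under radial reflections. Pullbacks commute with the exterior derivative, so the bound persists.

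Let $\tau$ be the translation by $(\pi,0,0,0)$. We place a copy of $(A,-e)$ around $\tau\BB$, so that $A$ is even and $e$ is odd under $\tau$. The error $f=\DD_je^j$ is smooth, odd, and $O(\epsilon)$ in $L^{4/3}$. It vanishes outside the connected domain $\Omega=\TT^4\setminus(\BB\cup\tau\BB)$.

On functions of mean zero in $\Omega$, the Euclidean divergence has a right inverse $\mathcal B$ which maps $W_0^{k,4/3}(\Omega)$ to $W_0^{k+1,4/3}(\Omega)$ for all $k\geq0$. This is Bogovskii's operator \cite[\S III.3]{Ga}. By averaging we may assume that it commutes with $\tau$. Since $W^{1,4/3}\subset L^2$ and $\|A\|_{L^4}\ls\epsilon$, a Neumann series gives an odd solution to
\[
\sigma+[A_j,\mathcal B^j\sigma]=f,\qquad \|\sigma\|_{L^{4/3}}\ls\epsilon .
\]
By iteration $\sigma\in W_0^{k,4/3}(\Omega)$ for all $k$. We conclude by replacing $e$ with $e-\mathcal B\sigma$.
\end{proof}

\begin{lemma}\label{gauge}
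Let $(\phi,g)$ be almost flat, and let $a(t)$, $t\in I$, be a smooth path of connections on $\TT^4$ with $\dv a(0)=0$ and
\[
\|a(0)\|_{H^1}+\|(F_a,\p_ta)\|_{L^\infty L^2}\le\epsilon\ll1 .
\]
Then a smooth gauge change takes $(0,a)$ to a connection $(A_0,A)$ which satisfies \eqref{coul} and is $O(\epsilon)$ in $L^\infty H^1$.
\end{lemma}

\begin{proof}
Set $A=OaO^{-1}-\nabla O\,O^{-1}$ and $E=O\,\p_ta\,O^{-1}$. We solve $\p_tO=-A_0O$ with $O(0)=1$, where $A_0$ is the mean zero solution to
\[
\p_j\Bigl(\varrho g^{jk}\bigl(E_k+\p_kA_0+[A_k,A_0]\bigr)+\p_t(\varrho g^{jk})A_k\Bigr)=0 .
\]
Since $\p_tA=E+\nabla A_0+[A,A_0]$, this preserves $\dv A=0$. While $\|A\|_{L^4}$ is small, the elliptic equation is uniquely solvable with $\|A_0\|_{H^1}\ls\epsilon+\|A\|_{L^2}$, and we have an ordinary differential equation for $O$ in each high Sobolev space. Gronwall's inequality gives $\|A\|_{L^2}\ls\epsilon$. The div-curl estimate
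\[
\|A\|_{H^1}\ls\|F_a\|_{L^2}+\|A\|_{L^4}^2+\|A\|_{L^2}
\]
and continuity then give $\|A\|_{H^1}\ls\epsilon$. Likewise $\|A\|_{W^{1,3}}\ls\|F_a\|_{L^3}+\epsilon\|A\|_{L^{12}}+\epsilon$, which bounds $A$ in the subcritical space $W^{1,3}$. The div-curl system and the relation $\nabla O=Oa-AO$ now bound all higher norms, so $O$ exists on all of $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose spatial coordinates with $g(p)=\delta_{jk}$ and rescale by $t(p)-s$. We may add a constant to $\phi$, since this changes neither \eqref{ym} nor $\cE$. As $r_0\to0$, uniformly for $p\in\mathcal K$, the rescaled metric converges smoothly to the flat one and $S_s(p)$ converges smoothly to $\BB$. After a time independent change of coordinates close to the identity, $S_s(p)=\BB$. Cutting off the metric outside $2\BB$, we obtain an almost flat pair on $[0,1]\times\TT^4$. We extend the data by Lemma~\ref{extend}.

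In the temporal gauge, \eqref{ym} and the Bianchi identity form a semilinear symmetric hyperbolic system for $(A,E,F)$, which propagates the constraints. As $\p_tA=E$, its smooth solution continues as long as $\|(E,F)\|_{L^\infty}$ is bounded. The energy satisfies $\frac d{dt}\cE\ls\cE$, so it remains $O(\epsilon_0)$.

We apply Lemma~\ref{gauge} first to the straight path from $0$ to $A(0)$, with the metric frozen at $t=0$, to put the data in the Coulomb gauge. Then we apply it to the solution, on any compact interval of existence. If $\epsilon_0$ is small, at most $t_0^{-1}+1$ applications of Theorem~\ref{apriori} bound $(A,E)$ in $H^4\times H^3$, independently of the interval. This bounds the gauge invariant quantity $\|(E,F)\|_{L^\infty}$, so the solution is smooth on $[0,1]\times\TT^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
a) If $q\notin\cD$, a minimum point of $t$ on the compact set $(J^-(q)\cap\{t\ge0\})\setminus\cD$ is a first singular point. Let $p$ be any such point, and suppose that $\cE(S_s(p))<\epsilon_0$ for some $s$ close to $t(p)$. For $p'$ slightly in the future of $p$ we still have $S_s(p')\subset\cD$ and $\cE(S_s(p'))<\epsilon_0$. Theorem~\ref{main} at $p'$ and local uniqueness show that $p\in\cD$, a contradiction. If $\Sigma$ is compact, the total energy is bounded on bounded time intervals. Since the sets $S_s(p)$ for distinct simultaneous points $p$ are eventually disjoint, the last claim follows.

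b) The current $\mathbf T(X,\cdot)$ is divergence free. By the dominant energy condition,
\[
c\,\cE(S_s(p))\le\int_{S_s(p)}\mathbf T(X,\mathbf n)\le\int_{t=0}\mathbf T(X,\mathbf n)<c\epsilon_0 .
\]
Hence there is no first singular point. The same argument applies to the past.
\end{proof}

\section{The half wave equation}\label{s:half}

We fix a solution as in Theorem~\ref{apriori}. On $1$-forms we use the inner product given by $g$ and $\varrho\,dx$. Let $\PP$ be the orthogonal projection onto divergence free forms, let $\Delta_1\ge0$ be the associated Hodge Laplacian, and set $\Lambda=(1+\Delta_1)^{1/2}$. The pseudodifferential operators $\PP$ and $\Lambda$ are real, commute, and depend smoothly on $t$. Their principal symbols are $\Pi(\xi)$ and $h$, where $\Pi(\xi)$ is the $g$-orthogonal projection onto $\xi^\perp$. We set
\[
u=\Lambda A+i\PP E,\qquad Y=(E,\nabla A_0).
\]
Then $\PP u=u$ and $A=\sum_\nu A_{(\nu)}$, with $A_{(\nu)}=\PP\Lambda^{-1}\re u_\nu$. Denote
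\[
Q_1(a,b)_j=[a^k,\nabla_kb_j],\qquad Q_2(a,b)_j=[a^k,\nabla_jb_k],
\]
where $\nabla$ is the Levi-Civita connection of $g$. In the Coulomb gauge we have
\begin{align*}
\p_tA&=E+\nabla A_0+[A,A_0],\\
\p_tE&=-\Delta_1A+(2Q_1-Q_2)(A,A)+[A^k,[A_k,A]]-[A_0,E]+\Psi^0E .
\end{align*}
Applying $\PP$ we obtain
\begin{equation}\label{hw}
\begin{gathered}
Lu=i\PP(2Q_1-Q_2)(A,A)+\cC,\\
\cC=\Psi^0(u,Y)+\Psi^0[A_0,E]+\Psi^1[A_0,A]+\Psi^0(A\cdot A\cdot A).
\end{gathered}
\end{equation}
Differentiating $\dv A=0$ in time, and using $\dv E=-[A^j,E_j]$, we also get
\[
\dv\nabla A_0=[A^j,E_j-\p_jA_0]+\Psi^1A .
\]
Therefore
\begin{equation}\label{ell}
Y=\Psi^0u+\Psi^{-1}(A\cdot Y),\qquad A_0=\Psi^{-2}u+\Psi^{-2}(A\cdot Y).
\end{equation}

From now on we make the bootstrap assumption
\begin{equation}\label{boot}
\|a\|_{\ell^2}\le\ve\le1,\qquad a_\lambda=\|u_\lambda\|_{S_\lambda}+\|Y_\lambda\|_{L^\infty L^2}+\lambda^{-1/2}\|Y_\lambda\|_{L^2M}.
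\end{equation}
With $\delta=1/100$ we define the frequency envelopes
\[
c_\lambda=\sum_\nu\min\{(\lambda/\nu)^\delta,(\nu/\lambda)^4\}\,a_\nu,\qquad \tilde c_\lambda=\sum_\nu\min\{\lambda/\nu,\nu/\lambda\}^\delta a_\nu .
\]
Then $c_\lambda\le\tilde c_\lambda$ and $\|\tilde c\|_{\ell^2}\ls\ve$. For $w=Y$ or $w=\nabla A$, the pair $f=P_\nu(\nu A,w)$ satisfies
\begin{equation}\label{str}
\|f\|_{L^\infty L^2}+\nu^{-1/2}\|f\|_{L^2M}+\nu^{-3/2}\|f\|_{L^2L^\infty}\ls c_\nu .
\end{equation}
The same holds for $f=(\nu A_{(\nu)},\nabla A_{(\nu)})$.

\begin{lemma}\label{prod}
There is a sequence $\gamma_R$ with $\|\gamma\|_{\ell^2}\ls\ve$ so that for $w$ as above and $\lambda^{-1}\ls R\le1$ we have
\begin{equation}\label{p1}
\lambda^{-1}\|P_\lambda(A\cdot w)\|_{L^\infty L^2}+\lambda^{-1/2}\|P_\lambda(A\cdot w)\|_{L^2L^2}\ls\ve c_\lambda,
\end{equation}
\begin{equation}\label{p2}
\|P_\lambda(A\cdot w)\|_{L^1L^2_R}\ls\lambda R\,(\tilde c_\lambda^2+\gamma_{1/\lambda}\gamma_R).
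\end{equation}
\end{lemma}

\begin{proof}
Suppose first that one factor has frequency about $\lambda$ and the other has frequency $\nu\ls\lambda$. We place the latter in $L^\infty_x$. By \eqref{bern} and \eqref{str}, the contribution to \eqref{p1} is $O((\nu/\lambda)^{1/2}c_\nu c_\lambda)$, and the contribution to \eqref{p2} is $\lambda R$ times this.

If both factors have frequency about $\nu\gg\lambda$ we use \eqref{hh}. The contribution to \eqref{p1} is $O((\lambda/\nu)^{1/2}c_\nu^2)$. The bound \eqref{p2} follows by Cauchy--Schwarz in $\nu$, with
\[
\gamma_R^2=\sum_\nu\nu^{-1}R^{-2}\|P_\nu(\nu A,\nabla A,Y)\|_{L^2L^2_R}^2 .\qedhere
\]
\end{proof}

By \eqref{ell}, \eqref{p1} and \eqref{bern},
\begin{equation}\label{ybd}
a_\lambda\ls\sum_\nu\min\{\lambda/\nu,\nu/\lambda\}^N\|u_\nu\|_{S_\nu}+\ve c_\lambda .
\end{equation}
Using also \eqref{p2} with $R=\lambda^{-1}$, we obtain
\begin{equation}\label{a0}
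\|P_\lambda A_0\|_{L^2L^2}\ls\lambda^{-3/2}c_\lambda,\qquad \sum_\lambda\|P_\lambda A_0\|_{L^1L^\infty}\ls\ve .
\end{equation}
The last bound is the first place where the summation in the $M$ norm is needed. Throughout the sequel we write $\ell=1+|\log\theta|$.

\begin{lemma}\label{cubic}
The functions $\cC_\lambda=P_\lambda\cC+i[H,P_\lambda]u$ satisfy
\begin{equation}\label{c1}
\|\cC_\lambda\|_{L^1L^2}\ls(|I|+\ve)c_\lambda ,
\end{equation}
\begin{equation}\label{c2}
\sum_{\lambda\gtrsim\theta^{-2}}\|\cC_\lambda\|_{L^1L^2_{1/(\lambda\theta)}}\ls\ve\ell,\qquad\theta\ls1 .
\end{equation}
\end{lemma}

\begin{proof}
Put $d=\lambda\theta^2$ and $R=(\lambda\theta)^{-1}$, so that $\lambda^{1/2}R=d^{-1/2}$. The linear terms are $O(c_\lambda)$ in $L^\infty L^2$ and $O(d^{-1/2}c_\lambda)$ in $L^2L^2_R$. This gives both bounds for them.

For $A\cdot A\cdot A$ with frequencies $\nu_1\le\nu_2\le\nu_3$, \eqref{str} and \eqref{hh} give the $L^1L^2$ bounds
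\[
(\nu_1\nu_2)^{1/2}\lambda^{-1}c_{\nu_1}c_{\nu_2}c_\lambda\quad(\nu_3\approx\lambda),\qquad
\lambda\nu_1^{1/2}\nu_3^{-3/2}c_{\nu_1}c_{\nu_3}^2\quad(\nu_2\approx\nu_3\gg\lambda).
\]
In the two terms containing $A_0$, suppose that its frequency is comparable to the largest one. Let $\nu$ be the frequency of the other factor. The first part of \eqref{a0} gives the $L^1L^2$ bounds $(\nu/\lambda)^{1/2}c_\nu c_\lambda$ if $\nu\ls\lambda$, and $(\lambda/\nu)c_\nu^2$ if $\nu\gg\lambda$. All of these contributions add up to $O(c_\lambda\tilde c_\lambda)$, which suffices for \eqref{c1} and \eqref{c2}.

It remains to consider $A_0$ at frequency $\nu\ll\lambda$. This term is $O(\|P_\nu A_0\|_{L^1L^\infty}c_\lambda)$ in $L^1L^2$. By \eqref{a0} we get \eqref{c1}. We also get the part $\nu\ge d$ of \eqref{c2}, where each $\nu$ occurs for $O(\ell)$ values of $\lambda$. For $\nu<d$ we use $\|P_\nu A_0\|_{L^2L^\infty}\ls\nu^{1/2}c_\nu$ instead. The $L^1L^2_R$ norm is then $O((\nu/d)^{1/2}c_\nu c_\lambda)$, which is summable.
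\end{proof}

We will also need some crude bounds for the entire nonlinearity:
\begin{equation}\label{crude1}
\|Lu_\lambda\|_{\lambda^{1/2}L^2L^2+L^1L^2}\ls c_\lambda,\qquad \|Lu_\lambda\|_{L^\infty L^2}\ls\lambda,
\end{equation}
\begin{equation}\label{crude2}
\|Lu_\lambda\|_{L^1L^2_R}\ls\lambda R\,c'_\lambda\quad(\lambda^{-1}\ls R\le1),\qquad \|c'\|_{\ell^2}\ls\ve .
\end{equation}
The first bound means that $Lu_\lambda$ is the sum of an $O(\lambda^{1/2}c_\lambda)$ term in $L^2L^2$ and an $O(c_\lambda)$ term in $L^1L^2$. This and \eqref{crude2} follow from Lemma~\ref{prod} and \eqref{c1}. The $L^\infty L^2$ bound holds since, by Sobolev embeddings, the right side of \eqref{hw} is bounded in $H^{-1}$.

\section{The bilinear calculus}\label{s:bil}

We consider three waves with frequencies $\eta$, $\xi$ and $-\eta-\xi$, where $|\eta|\approx\mu$ and the other two have size $\lambda\gtrsim\mu$. Using the Euclidean metric we write
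\[
\omega=\xi/|\xi|,\qquad s=\eta\cdot\omega,\qquad \eta_\perp=\eta-s\omega .
\]
To an angle $\mu^{-1/2}\ls\theta\ls1$ we associate
\begin{equation}\label{param}
R=(\mu\theta)^{-1},\qquad d=\mu\theta^2\gtrsim1,\qquad \kappa=\mu^2\theta^{3/2}.
\end{equation}
We write $m\in\cM_\theta$ if $m(t,x,\eta,\xi)$ is a function of
\[
(t,\ x,\ \eta/\mu,\ R\eta_\perp,\ \xi/\lambda)
\]
with bounded derivatives, and is supported where $|\eta|\approx\mu$, $|\xi|\approx|\xi+\eta|\approx\lambda$ and $|\eta_\perp|\ls R^{-1}$. We call these the scaled variables. Since $(s\p_{\eta_j}+|\xi|\p_{\xi_j})\eta_\perp=-(\eta_\perp)_j\omega$, for such $m$ we have
\begin{equation}\label{der}
\p_\eta m\in R\cM_\theta,\qquad \p_\xi m\in(\lambda\theta)^{-1}\cM_\theta,\qquad (s\p_\eta+|\xi|\p_\xi)m\in\cM_\theta .
\end{equation}
The values of $m$ are trilinear forms on $\mathbb C^4\otimes\g$, and we set
\[
\cT_m(f_1,f_2,f_3)=\int\sum_{\eta,\xi}e^{ix\cdot(\eta+\xi)}m(t,x,\eta,\xi)\bigl(\hat f_1(\eta),\hat f_2(\xi),f_3(x)\bigr)\,dx .
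\]
Leaving one slot of a form $\cT$ free we obtain a bilinear operator $T$. Unless otherwise stated, the free slot is the third one. We write $\cT\in\cF_\theta$ if
\begin{equation}\label{f1}
|\cT(f_1,f_2,f_3)|\ls\kappa\|f_i\|_{L^2_R}\|f_j\|_{L^2}\|f_k\|_{L^2}\qquad\text{whenever }\{i,j,k\}=\{1,2,3\},
\end{equation}
and if, with either the second or the third slot free,
\begin{equation}\label{f2}
\|T(f_1,v)\|_{L^2_\rho}\ls\kappa\|f_1\|_{L^2_R}\|v\|_{L^2_\rho},\qquad\rho\gtrsim(\lambda\theta)^{-1}.
\end{equation}

\begin{lemma}\label{fixed}
If $m\in\cM_\theta$ then $\cT_m\in\cF_\theta$. In addition,
\begin{equation}\label{l1}
\|T_m(f,v)\|_{L^2}\ls\kappa^2\|f\|_{L^1_R}\|v\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Expanding $m$ in a Fourier series in $x$, we may assume that it does not depend on $x$. We first work on $\R^4$. If either $\xi$ or $\xi+\eta$ is fixed, then $\eta$ ranges over a set of measure $O(\mu^4\theta^3)=O(\kappa^2)$. By Cauchy--Schwarz, respectively Schur's test, on the Fourier side,
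\[
\|T_m(f,v)\|_{L^2}\ls\min\{\kappa\|f\|_{L^2},\ \kappa^2\|f\|_{L^1}\}\,\|v\|_{L^2}.
\]
Let $\rho=(\lambda\theta)^{-1}\ls R$ and $\chi_{y,R}=(1+|x-y|^2/R^2)^{-N}$. Write $f=\chi_{y,R}^{-1}(\chi_{y,R}f)$ and $v=\chi_{y,\rho}^{-1}(\chi_{y,\rho}v)$, and commute the two polynomials through $T_m$. This applies the operators $R^{-1}\p_\eta$ and $\rho^{-1}\p_\xi$ to $m$, and they preserve $\cM_\theta$. Hence
\begin{equation}\label{loc}
\|T_m(f,v)\|_{L^2(B(y,\rho))}\ls\min\{\kappa\|\chi_{y,R}f\|_{L^2},\ \kappa^2\|\chi_{y,R}f\|_{L^1}\}\,\|\chi_{y,\rho}v\|_{L^2}.
\end{equation}
This extends to periodic functions. Square summing over a lattice of centers $y$ gives \eqref{f2} and \eqref{l1}, as well as \eqref{loc} with $\rho$ replaced by $R$. The latter implies \eqref{f1}. The weights $\chi_{y,\rho}(y')$ are symmetric in $y$ and $y'$, so the last two slots are interchangeable.
\end{proof}

\begin{lemma}\label{symbol}
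Let $\Psi_j$ be operators of order zero, with symbols $\psi_j$ modulo $S^{-1}$. Let $\mu\ls\lambda\ls\lambda'$, and consider the form
\[
\int\Psi_1P_\mu f_1\cdot\Psi_2P_\lambda f_2\cdot\Psi_3P_{\lambda'}f_3\,dx .
\]
It is negligible if $\lambda'\gg\lambda$. Otherwise it belongs to $\cT_m+\mu^{-1}\cF_1$, where
\[
m=(\psi_1p_\mu)(\eta)\cdot(\psi_2p_\lambda)(\xi)\cdot(\psi_3p_{\lambda'})(-\eta-\xi)\in\cM_1 .
\]
If $\mu\ls1$ we can take $m=0$ instead.
\end{lemma}

\begin{proof}
Expand the three symbols in Fourier series in $x$. We obtain a rapidly convergent sum of forms with three multipliers and a factor $e^{ix\cdot\zeta}$. If $\lambda'\gg\lambda$ then $|\zeta|\gtrsim\lambda'$. Otherwise we commute $e^{ix\cdot\zeta}$ with the third multiplier, which produces $\cT_m$. The commutator and the lower order symbols contribute $\mu^{-1}$ times forms $\int K_1f_1\cdot K_2f_2\cdot K_3f_3$. Here the kernel of $K_1$ is $O(\mu^4\la\mu(x-y)\ra^{-N})$, and the same holds for $K_2$ and $K_3$ with $\lambda$ in place of $\mu$. Such forms satisfy \eqref{loc} with $\theta=1$.
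\end{proof}

Now let $\mu\gg1$. We call $n\in\cM_1$ \emph{null} if it vanishes when $\eta_\perp=0$. Given a smallest angle $\theta_0\gtrsim\mu^{-1/2}$ we decompose
\begin{equation}\label{ang}
n=\sum_{\theta_0\le\theta\ls1}n_\theta,\qquad n_\theta=n\,p(R|\eta_\perp|)\quad\text{for }\theta>\theta_0 ,
\end{equation}
where $n_{\theta_0}$ collects the remaining angles. For null $n$ we have $n_\theta\in\theta\cM_\theta$. For signs $\iota_1,\iota_2,\iota_3$ we set
\[
\Omega=\iota_1h_1+\iota_2h_2+\iota_3h_3,\qquad h_1=h(\eta),\quad h_2=h(\xi),\quad h_3=h(\xi+\eta).
\]

\begin{lemma}\label{nf}
Let $n\in\cM_1$ be null and $\theta>\theta_0$. Then $m=in_\theta/\Omega\in\theta d^{-1}\cM_\theta$, and
\begin{equation}\label{nfid}
\frac d{dt}\cT_m(f_1,f_2,f_3)=(\cT_{n_\theta}+\cT')(f_1,f_2,f_3)+\sum_j\cT_m(\dots,L^{\iota_j}f_j,\dots)
\end{equation}
with $\cT'\in\theta d^{-1}\cF_\theta$. If $\mu\ll\lambda$ and $\iota_2=\iota_3$, the same identity holds for the undecomposed symbol $n$, with $m=in/\Omega\in\lambda^{-1}\cM_1$ and $\cT'\in\lambda^{-1}\cF_1$.
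\end{lemma}

\begin{proof}
Heron's formula gives
\begin{equation}\label{heron}
\bigl((h_2+h_3)^2-h_1^2\bigr)\bigl(h_1^2-(h_2-h_3)^2\bigr)=4|\eta_\perp\wedge\xi|_g^2 .
\end{equation}
On the support of $n_\theta$, the right side is $(\lambda\mu\theta)^2$ times a smooth function of the scaled variables which is bounded from below. The left side has four linear factors, one of which is $\pm\Omega$. Two of them are $\lambda$ times a smooth function, and two are $\mu$ times a smooth function. Hence $d/\Omega$ is smooth, and $m\in\theta d^{-1}\cM_\theta$.

Since $\p_tm$ belongs to the same class, it remains to show that
\[
\sum_j\iota_j\cT_m(\dots,Hf_j,\dots)-\cT_{\Omega m}\in\theta d^{-1}\cF_\theta .
\]
Let $\mathsf h=\sum_\zeta e^{ix\cdot\zeta}\mathsf h_\zeta(\xi)$ be the full symbol of $H$, and expand $m$ in the same way. The term $j=3$ has symbol $\sum_\zeta e^{ix\cdot\zeta}\mathsf h(\xi+\eta+\zeta)m_\zeta$, which equals $h_3m$ modulo $\theta d^{-1}\cM_\theta$. The term $j=1$ has symbol
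\[
\sum_\zeta e^{ix\cdot\zeta}\mathsf h_\zeta(\eta)\,m(\eta+\zeta,\xi)=\mathsf h(\eta)m-i\p_x\mathsf h(\eta)\cdot\p_\eta m+r .
\]
By Taylor's formula and \eqref{der}, $r$ is a rapidly convergent superposition of symbols of the form $e^{ix\cdot\zeta}m'(\eta+\sigma\zeta,\xi)$, with $0\le\sigma\le1$ and $m'\in\mu R^2\cdot\theta d^{-1}\cM_\theta$. The translation in $\eta$ only multiplies $f_1$ and $f_3$ by unimodular functions, so it does not affect \eqref{loc}. As $\mu R^2=d^{-1}\ls1$, the remainder $r$ is acceptable. The term $j=2$ is similar, with $\lambda(\lambda\theta)^{-2}\ls1$ in place of $\mu R^2$. The part of $\mathsf h$ of order zero is also acceptable. We are left with
\[
\mathcal Vm,\qquad \mathcal V=\iota_1\p_xh(\eta)\cdot\p_\eta+\iota_2\p_xh(\xi)\cdot\p_\xi .
\]
By \eqref{der}, $\mathcal V$ loses at most a factor $\theta^{-1}$. So we may assume that $\theta\ll1$, and split the support according to the sign of $s$. If $\iota_1\iota_2s>0$, then by homogeneity
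\[
\mathcal V=\iota_2\,\p_xh(\omega)\cdot(s\p_\eta+|\xi|\p_\xi)+O(\eta_\perp)\cdot\p_\eta ,
\]
which preserves $\cM_\theta$ by \eqref{der}. If $\iota_1\iota_2s<0$, then at $\eta_\perp=0$ we have $|\Omega|=2h_1$ or $|\Omega|=2h_2$. Thus $m\in\theta\mu^{-1}\cM_\theta=\theta^3d^{-1}\cM_\theta$, and the loss is affordable.

In the last case of the lemma $|\Omega|\approx\lambda$, and the same computation applies with $\theta=1$.
\end{proof}

We always give the sign $-$ to the free slot. Then \eqref{nfid} reads
\begin{equation}\label{nfop}
T_{n_\theta}(f,v)=LT_m(f,v)-T_m(Lf,v)-T_m(f,Lv)-T'(f,v).
\end{equation}
Here and below we suppress the signs of the inputs, and $L$ stands for $L^-$ on a conjugated input.

\begin{proposition}\label{null}
Let $n\in\lambda^{-1}\cM_1$ be null and $\nu_1,\nu_2\ls\lambda$. For any free slot and any signs we have
\[
\|T_n(f^\pm,v^\pm)\|_{\cN}\ls(\mu/\lambda)^{1/2}\|f\|_{S_{\nu_1}}\|v\|_{S_{\nu_2}} .
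\]
\end{proposition}

\begin{proof}
Normalize $f$ and $v$, and use \eqref{ang} with $\theta_0\approx\mu^{-1/2}$. Both inputs are $O(\lambda^{1/2}R)$ in $L^2L^2_R$, so \eqref{f1} gives
\[
\|T_{n_\theta}(f,v)\|_{L^2L^2}\ls\theta\lambda^{-1}\kappa\cdot\lambda^{1/2}R=d^{1/2}\sigma,\qquad\sigma=(\theta\mu/\lambda)^{1/2}.
\]
For $\theta=\theta_0$ we have $d\approx1$, and this term is $O(\sigma)$ in $L^1L^2$. For $\theta>\theta_0$ we split both inputs by Lemma~\ref{atoms}(c). Since $d^{-1/2}\ls\lambda^{1/2}R$, the functions $f'$ and $v'$ retain the $L^2L^2_R$ bound. By \eqref{nfop} we have $T_{n_\theta}(f,v)=Lb+e$, with $b=T_m(f',v')$ and
\[
e=T_{n_\theta}(f'',v)+T_{n_\theta}(f',v'')-T_m(Lf',v')-T_m(f',Lv')-T'(f',v').
\]
From \eqref{f1} we get $\|b\|_{L^\infty L^2}+d^{1/2}\|b\|_{L^2L^2}\ls\sigma$, and the same for $T'(f',v')$. In each of the other four terms we place $f''$, $v''$, $Lf'$ or $Lv'$ in $L^2L^2$, and the other factor in $L^2L^2_R$. This gives $\|e\|_{L^1L^2}\ls\sigma$. Thus $T_{n_\theta}(f,v)$ is $O(\sigma)$ times a $d$-atom, and we can sum in $\theta$.
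\end{proof}

\section{The a priori estimate}\label{s:close}

The difference $Q_2(a,b)-Q_2(b,a)=\nabla[a^k,b_k]$ is annihilated by $\PP$. Hence in $Q_2$ we can always put the derivative on the lower frequency, and rewrite \eqref{hw} as
\begin{equation}\label{split}
Lu=i\PP\cQ+i\PP J+\cC,\qquad \cQ=2\sum_{\nu\le2^{-10}\nu'}Q_1(A_{(\nu)},A_{(\nu')}),\qquad J=\sum_{\nu\ls\nu'}J_{\nu\nu'} .
\end{equation}
Here $J_{\nu\nu'}$ is a real combination of $Q_1(A_{(\nu')},A_{(\nu)})$ and $Q_2(A_{(\nu')},A_{(\nu)})$ with bounded coefficients. By \eqref{str} and Cauchy--Schwarz in $R$,
\begin{equation}\label{kato}
\sum_{R\le1}R^{-2}\|J\|_{L^1L^1_R}\ls\sum_{\nu\ls\nu'}(\nu/\nu')^{1/2}c_\nu c_{\nu'}\ls\ve^2 .
\end{equation}

The term $\cQ$ is not perturbative. At frequency $\lambda$ its main part is given by the skew-adjoint operator $W=\sum_{\mu\ll\lambda}W_\mu$, where
\[
W_\mu=\frac i2\,\tP_\lambda\Bigl(\ad(A_{(\mu)}^k)\,\p_kH^{-1}+H^{-1}\p_k\ad(A_{(\mu)}^k)\Bigr)\tP_\lambda .
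\]

\begin{proposition}\label{pert}
We have $\|(L-W)u_\lambda\|_{\cN}\ls(|I|+\ve)c_\lambda$.
\end{proposition}

\begin{proof}
The term $\cC_\lambda$ is covered by \eqref{c1}. By Lemma~\ref{symbol}, $P_\lambda\PP Q_j(A_{(\nu_1)},A_{(\nu_2)})$ is negligible unless the two largest of $\lambda,\nu_1,\nu_2$ are comparable. If they are, and $\mu$ is the smallest, it has the form
\begin{equation}\label{form}
\nu_1^{-1}\sum_{\pm,\pm}(T_n+\mu^{-1}T)(\tP_{\nu_1}u^\pm,\tP_{\nu_2}u^\pm),\qquad n\in\cM_1,\quad\cT\in\cF_1 .
\end{equation}
If $\xi_1,\xi_2$ are the input frequencies, then $n$ contains the factor $\Pi(\xi_1)\xi_2$ for $j=1$ and $\Pi(\xi_1+\xi_2)\xi_2$ for $j=2$. So $n$ is null.

For $J_{\nu\nu'}$, the frequency $\nu_1=\nu'$ is comparable to the largest one. Proposition~\ref{null} bounds the $T_n$ term by $(\mu/\nu')^{1/2}c_\nu c_{\nu'}$, with $\mu\approx\min\{\nu,\lambda\}$. By \eqref{f1} the $T$ term is $O(\nu'^{-1/2}c_\nu c_{\nu'})$ in $L^2L^2$. These bounds add up to $O(\ve c_\lambda)$.

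For $\cQ$ we have $\nu_1=\mu$ and $\nu_2\approx\lambda$. The $T$ terms are $O(\mu^{-1/2}c_\mu c_\lambda)$ in $L^2L^2$, and the terms with $\mu\approx\lambda$ are covered by Proposition~\ref{null}. Let $1\ll\mu\ll\lambda$. It suffices to obtain the bound $(\mu/\lambda)^{1/2}c_\mu c_\lambda$ in each of the following two cases.

{\bf Case 1:} the high frequency input is $\bar u$. Call the inputs $f$ and $v$, and use \eqref{nfop} as given by the last part of Lemma~\ref{nf}. By \eqref{f1}, $\mu^{-1}T_n(f,v)$ is $O(\mu^{1/2}c_\mu c_\lambda)$ in $L^2L^2$. The functions $b=\mu^{-1}T_m(f,v)$ and $\mu^{-1}T'(f,v)$ are $O(\mu^{1/2}\lambda^{-1}c_\mu c_\lambda)$ in $L^2L^2$ and $O(\mu\lambda^{-1}c_\mu c_\lambda)$ in $L^\infty L^2$. By \eqref{crude1},
\[
\mu^{-1}\|T_m(Lf,v)\|_{L^1L^2}+\mu^{-1}\|T_m(f,Lv)\|_{L^1L^2}\ls\frac\mu\lambda\Bigl(\frac{\lambda^{1/2}}{\mu^{1/2}}+1\Bigr)c_\mu c_\lambda .
\]
Thus we obtain the desired multiple of a $\lambda$-atom.

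{\bf Case 2:} the high frequency input is $u$. We sum over $\nu_2$ and subtract $W_\mu u_\lambda=W_\mu P_\lambda\PP u$, to which Lemma~\ref{symbol} applies with the same error as above. Set
\begin{equation}\label{beta}
\beta(\eta,\xi)f=-\frac{p_\mu(\eta)}{h_1}\ad\la\Pi(\eta)f,\xi\ra_g,\qquad \varphi=\frac12\,\tilde p_\lambda(\xi)\tilde p_\lambda(\xi+\eta)\Bigl(\frac1{h_2}+\frac1{h_3}\Bigr).
\end{equation}
As a bilinear expression in $(\re u,u)$, the difference has the symbol
\[
\beta\,\Bigl(h_2^{-1}p_\lambda(\xi+\eta)\Pi(\xi+\eta)-\varphi\,p_\lambda(\xi)\Bigr)\Pi(\xi).
\]
Here $\beta$ is null and has size $\lambda/\mu$. The remaining factor is smooth on the scale $\lambda$ and vanishes at $\eta=0$, so it has size $\mu/\lambda^2$. The product is a null symbol in $\lambda^{-1}\cM_1$, and Proposition~\ref{null} applies.
\end{proof}

Our main estimate for the magnetic evolution contains \eqref{morrey}.

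\begin{proposition}\label{linear}
Assume \eqref{boot}. Then for all smooth $v$ with $v=\tP_\lambda v$ we have
\[
\|v\|_{S_\lambda}\ls\|v(0)\|_{L^2}+\|(L-W)v\|_{\cN}.
\]
\end{proposition}

We postpone its proof to the next two sections.

\begin{proof}[Proof of Theorem~\ref{apriori}]
We combine Propositions~\ref{pert} and \ref{linear} with \eqref{ybd}. For $k=0$ and $k=3$ we have $\|\lambda^kc_\lambda\|_{\ell^2}\ls\|\lambda^ka_\lambda\|_{\ell^2}$, and these norms are finite since the solution is smooth. Hence
\[
\|\lambda^ka_\lambda\|_{\ell^2}\ls\|u(0)\|_{H^k}+(t_0+\ve)\|\lambda^ka_\lambda\|_{\ell^2}.
\]
We fix $t_0$ and $\ve$ so that the last term can be absorbed. For $k=0$ and $\epsilon_1\ll\ve$ this improves \eqref{boot}. For a smooth solution, $\|a\|_{\ell^2}$ depends continuously on the right endpoint of $I$, and its limit as $|I|\to0$ is $O(\epsilon_1)$. Therefore \eqref{boot} holds on all of $I$. The case $k=3$ then gives the theorem.
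\end{proof}

\section{A normal form for the magnetic term}\label{s:mag}

We fix $\lambda$ and show that $W$ is a square summable superposition of operator valued atoms, modulo $L^1\cL$. For each pair $(\mu,\theta)$ we use \eqref{param}, as well as
\[
D=\mu\theta^{3/2}\gtrsim d .
\]

\begin{proposition}\label{struct}
There is a finite decomposition
\[
W=W_*+\sum_{\mu,\theta}W_{\mu\theta},\qquad W_{\mu\theta}=[L,B_{\mu\theta}]+Z_{\mu\theta},
\]
with $1\ll\mu\ll\lambda$ and $\mu^{-1/2}\ls\theta\ls1$. All operators are skew-adjoint, the range of $B_{\mu\theta}$ is localized at frequency $|\xi|\approx\lambda$, and the following hold.

(i) Atomic bounds:
\begin{equation}\label{w1}
D^{-1/2}\|W_{\mu\theta}\|_{L^2\cL}+D^{1/2}\|B_{\mu\theta}\|_{L^2\cL}+\|B_{\mu\theta}\|_{L^\infty\cL}\ls\theta^{1/5}c_\mu .
\end{equation}

(ii) Error bounds:
\begin{equation}\label{w2}
\|W_*\|_{L^1\cL}\ls\ve,\qquad\sum_\mu\|Z_{\mu\theta}\|_{L^1\cL}\ls\theta^{1/5}\ve .
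\end{equation}

(iii) Localization in space and regularity in time: for $\rho\ge(\lambda\theta)^{-1}$,
\begin{equation}\label{w3}
\|B_{\mu\theta}(t)\|_{L^2_\rho\to L^2_\rho}\ls\theta^{1/5}c_\mu,\qquad\|[L,B_{\mu\theta}]\|_{L^\infty\cL}\ls\mu .
\end{equation}
\end{proposition}

In this section the null symbols belong to $\mu^{-1}\cM_1$, and we write $T(f)$ for the operator $T(f,\cdot)$. Lemmas~\ref{fixed} and \ref{nf} then give
\begin{equation}\label{ops}
d^{-1}\|T_{n_\theta}(f)\|+\|T_m(f)\|+\|T'(f)\|\ls\theta^{1/2}\|f\|_{L^2_R}.
\end{equation}
This holds on $L^2$ and on $L^2_\rho$ for $\rho\gtrsim(\lambda\theta)^{-1}$, and also for the adjoints. We recall that
\begin{equation}\label{umu}
\|\tP_\mu u\|_{L^2L^2_R}\ls d^{-1/2}c_\mu .
\end{equation}

The natural choice for $B_{\mu\theta}$ is $T_m(u)$, which leaves the error $T_m(Lu)$. Neither $\cQ$ nor $J$ contributes to this error in a way which is directly summable in $\mu$. We remove $\cQ$ by a second normal form.

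\begin{lemma}\label{second}
For $\theta\ls1$ and $\mu\gtrsim\theta^{-2}$ there are functions $b=b_{\mu\theta}$ and $e=e_{\mu\theta}$ so that
\[
L\tP_\mu u=i\tP_\mu\PP J+Lb+e ,
\]
\begin{equation}\label{b1}
\|b\|_{L^\infty L^2}+d^{1/2}\|b\|_{L^2L^2}+\mu^{-1}\|Lb\|_{L^\infty L^2}\ls\ell^2c_\mu,
\end{equation}
\begin{equation}\label{b2}
\sum_\mu\Bigl(\|e\|_{L^1L^2_R}+d\|b\|_{L^1L^2_R}\Bigr)\ls\theta^{-1/4}\ell^2\ve .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{c2} we can include in $e$ the terms $\cC_{\mu'}$ with $\mu'\approx\mu$. It remains to decompose $i\tP_\mu\PP\cQ$. We use \eqref{form}, with low frequency $\nu$ and high frequency about $\mu$. By \eqref{f2} and \eqref{umu} the $T$ terms are $O(\nu^{-1/2}c_\nu d^{-1/2}c_\mu)$ in $L^1L^2_R$, and we put them into $e$ as well. The other terms have the form
\[
T_n(f,v),\qquad f=\tP_\nu u^\pm,\quad v=\tP_{\mu'}u^\pm,\quad n\in\nu^{-1}\cM_1\ \text{ null}.
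\]
We apply Section~\ref{s:bil} with $(\nu,\mu,\alpha)$ in place of $(\mu,\lambda,\theta)$, and write $R'=(\nu\alpha)^{-1}$ and $d'=\nu\alpha^2$. As the smallest angle we take
\[
\alpha_0\approx\min\{1,(D/\nu)^{1/3}\},
\]
and we make no angular decomposition if $\nu\le D$. Note that $\alpha_0\gtrsim\theta^{1/2}$ and $\alpha_0\gtrsim\nu^{-1/2}$. In particular \eqref{ops} holds on $L^2_R$ for all $\alpha\ge\alpha_0$.

The piece $\alpha=\alpha_0$ is put into $e$. By \eqref{ops} and \eqref{umu} its $L^1L^2_R$ norm is bounded by
\[
\nu^{1/2}\alpha_0^{3/2}c_\nu\,d^{-1/2}c_\mu\approx\theta^{-1/4}\min\{1,(\nu/D)^{1/2}\}\,c_\nu c_\mu .
\]
By Young's inequality, the sum over $\nu\ls\mu$ and $\mu$ is $O(\theta^{-1/4}\ell\ve^2)$.

For each $\mu$ there are $O(\ell^2)$ remaining pieces, and they satisfy $D\le\nu\ls\mu$ and $d'\gtrsim D\gtrsim d$. We split $v=v'+v''$ by Lemma~\ref{atoms}(c) with parameter $d'$. By \eqref{nfop},
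\[
T_{n_\alpha}(f,v)=LT_m(f,v')+\bigl(T_{n_\alpha}(f,v'')-T_m(f,Lv')-T'(f,v')\bigr)-T_m(Lf,v').
\]
Let $b$ be the sum of the terms $T_m(f,v')$, and put the rest into $e$. The operator $T_m(f)$ has norm $O(c_\nu)$ in $L^\infty_t$ and $O(d'^{-1/2}c_\nu)$ in $L^2_t$, while $\|v'\|_{L^2L^2_R}\ls d^{-1/2}c_\mu$. Hence
\[
\|T_m(f,v')\|_{L^\infty L^2}+d^{1/2}\|T_m(f,v')\|_{L^2L^2}+d\|T_m(f,v')\|_{L^1L^2_R}\ls c_\nu c_\mu .
\]
By \eqref{nfop} and \eqref{crude1} we also have $\|LT_m(f,v')\|_{L^\infty L^2}\ls\mu c_\mu$. This proves \eqref{b1}. The three terms in parentheses are $O(c_\nu c_\mu)$ in $L^1L^2$. For the last term, \eqref{crude2} gives
\[
\|T_m(Lf,v')\|_{L^1L^2}\ls\alpha^{1/2}\nu R'\sum_{\nu'\approx\nu}c'_{\nu'}c_\mu\ls\theta^{-1/4}\sum_{\nu'\approx\nu}c'_{\nu'}c_\mu .
\]
Now \eqref{b2} follows by Cauchy--Schwarz in $\mu$, with $\mu/\nu$ and $\alpha$ fixed.
\end{proof}

For $J$ we sum over $\mu$ before taking norms, keeping $R$ fixed. The next lemma shows that a symbol which is odd in $s$ suffers no logarithmic loss.

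\begin{lemma}\label{odd}
Let $\Gamma(t,x,\zeta,\xi)$ be smooth, with bounded derivatives, and supported in $|\zeta|\ls1$, $|\xi|\approx1$. Fix $R$, and set
\[
q^0=\sum_\mu\frac Rs\,p\Bigl(\frac{|s|}\mu\Bigr)\,\Gamma(t,x,R\eta_\perp,\xi/\lambda),
\]
where the sum is over any set of dyadic $\mu$ with $R^{-1}\ll\mu\ll\lambda$ and $\mu\ls R^{-2}$. Then
\[
\|T_{q^0}(f,v)\|_{L^2}\ls R^{-2}\|f\|_{L^1_R}\|v\|_{L^2}.
\]
\end{lemma}

\begin{proof}
As before we may drop the dependence on $x$ and work on $\R^4$. With $\theta=(\mu R)^{-1}$, each summand belongs to $(R/\mu)\cM_\theta$. Note that
\begin{equation}\label{gain}
\kappa^2R/\mu=R^{-2},\qquad\sum_\mu(\theta+\mu/\lambda)\ls1 .
\end{equation}
If we apply $R^{-1}\p_\eta$ or $R^{-1}\p_\xi$ to $q^0$, we obtain a symbol of the same form, plus a sum of terms in $(\theta+\mu/\lambda)(R/\mu)\cM_\theta$. The latter are acceptable by \eqref{loc} and \eqref{gain}. We can therefore commute weights on the scale $R$, as in Lemma~\ref{fixed}. By Minkowski's inequality and translation invariance, it then suffices to prove for the Dirac mass $\delta_0$ that
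\begin{equation}\label{delta}
\|\la x/R\ra^{-5}T_{q^0}(\delta_0,v)\|_{L^2}\ls R^{-2}\|v\|_{L^2}.
\end{equation}

Up to a constant, $T_{q^0}(\delta_0)$ is the pseudodifferential operator with symbol
\[
R^{-2}\,\sigma(x\cdot\omega)\,\check\Gamma(x/R,\xi/\lambda),\qquad\check\Gamma(y,\xi)=\int_{\xi^\perp}e^{iy\cdot\zeta}\,\Gamma(\zeta,\xi)\,d\zeta ,
\]
where $\sigma(r)=\sum_\mu\sigma_0(\mu r)$ and $\sigma_0(r)=\int e^{irs}s^{-1}p(|s|)\,ds$. Since $\sigma_0$ is an odd Schwartz function, $\|\sigma\|_{L^\infty}\ls1$. The function $\la y\ra^{-5}\check\Gamma$ has five bounded derivatives in $\xi$, so a Fourier series in $\xi$ separates its variables. It remains to bound in $L^2$ the operator with symbol $\sigma(x\cdot\omega)$, acting on functions $v$ of frequency $\lambda$.

In polar coordinates let $V(r,\omega)=r^3\hat v(r\omega)$. The output is a multiple of
\[
\iiint e^{i(r+s)x\cdot\omega}\,\hat\sigma(s)V(r,\omega)\,ds\,dr\,d\omega .
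\]
Thus the operator acts on $V$ as the convolution with $\hat\sigma$ in $r$. It keeps the support in $r\approx\lambda$, since $|s|\ll\lambda$. By Plancherel's theorem in $r$, its norm is $O(\|\sigma\|_{L^\infty})$. This proves \eqref{delta}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{struct}]
By Lemma~\ref{symbol} we have $W_\mu=T_n(\re\tP_\mu u)$ up to an error of size $\mu^{-1/2}c_\mu$ in $L^2\cL$. Here $n=\beta\varphi\in\mu^{-1}\cM_1$ is null; see \eqref{beta}. We use \eqref{ang} with $\theta_0\approx\mu^{-1/2}$. By \eqref{ops} and \eqref{umu}, the piece $\theta_0$ has size $\mu^{-1/4}c_\mu$ in $L^2\cL$. These two terms, and all of $W_\mu$ when $\mu\ls1$, go into $W_*$.

Let $\theta>\theta_0$. With $b$ and $e$ from Lemma~\ref{second}, we define
\[
f=\tP_\mu u-b,\qquad B_{\mu\theta}=\frac12\sum_\pm T_{m_\pm}(f^\pm),\qquad m_\pm=\frac{in_\theta}{\pm h_1+h_2-h_3}.
\]
As $J$ is real, we have $L^\pm f^\pm=\pm i\tP_\mu\PP J+e^\pm$. The symbols $m_\pm$ contain the factor $p_\mu(\eta)\Pi(\eta)$, which annihilates gradients exactly. So $\tP_\mu\PP$ can be dropped, and \eqref{nfop} gives
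\[
[L,B_{\mu\theta}]=T_{n_\theta}(\re f)+T_q(J)+\frac12\sum_\pm\bigl(T_{m_\pm}(e^\pm)+T'_\pm(f^\pm)\bigr),
\]
where
\[
q=q_{\mu\theta}=\frac i2(m_+-m_-)=\frac{n_\theta h_1}{(h_2-h_3)^2-h_1^2}\in\frac R\mu\,\cM_\theta .
\]
We set
\[
W_{\mu\theta}=T_{n_\theta}(\re\tP_\mu u)+T_q(J),\qquad Z_{\mu\theta}=T_{n_\theta}(\re b)-\frac12\sum_\pm\bigl(T_{m_\pm}(e^\pm)+T'_\pm(f^\pm)\bigr),
\]
and include $-\sum_{\mu,\theta}T_{q_{\mu\theta}}(J)$ in $W_*$.

{\bf The bounds for $B_{\mu\theta}$ and $Z_{\mu\theta}$.} By \eqref{ops}, \eqref{umu} and \eqref{b1},
\[
\|B_{\mu\theta}\|_{L^\infty\cL}+d^{1/2}\|B_{\mu\theta}\|_{L^2\cL}\ls\theta^{1/2}\ell^2c_\mu .
\]
The same holds on $L^2_\rho$, and for $T'_\pm(f^\pm)$. Since $d^{1/2}=\theta^{1/4}D^{1/2}$, this gives the bounds for $B_{\mu\theta}$ in \eqref{w1} and \eqref{w3}. The bound for $[L,B_{\mu\theta}]$ follows from \eqref{nfop} and \eqref{ops}, because $\|Lf\|_{L^\infty L^2}\ls\ell^2\mu$. By \eqref{b2},
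\[
\sum_\mu\|Z_{\mu\theta}\|_{L^1\cL}\ls\theta^{1/2}\sum_\mu\Bigl(d\|b\|_{L^1L^2_R}+\|e\|_{L^1L^2_R}+\ell^2d^{-1/2}c_\mu\Bigr)\ls\theta^{1/4}\ell^2\ve .
\]

{\bf The bound for $W_{\mu\theta}$.} Its first term is $O(d^{1/2}c_\mu)$ in $L^2\cL$, by \eqref{ops} and \eqref{umu}. In the second term the pieces $J_{\nu\nu'}$ with $\nu'\ll\mu$ are negligible. For the others \eqref{str} gives
\[
\|J_{\nu\nu'}\|_{L^2L^1_R}\ls\nu'^{-1}\nu^{1/2}R\,c_\nu c_{\nu'} .
\]
By \eqref{l1} we get $\|T_q(J)\|_{L^2\cL}\ls R^{-1}\mu^{-1/2}c_\mu=d^{1/2}c_\mu$. This completes \eqref{w1}.

{\bf The bound for $W_*$.} We use \eqref{heron} and the relation $\Pi(\eta)\omega=-s^{-1}\Pi(\eta)\eta_\perp$. For $\theta\ll1$ they give
\[
q_{\mu\theta}=-\frac{p_\mu(\eta)}{s}\;p(R|\eta_\perp|)\,\frac{\ad\la\,\cdot\,,\Pi(\eta)\eta_\perp\ra_g}{|\eta_\perp\wedge\omega|_g^2}\;\frac{\varphi\,\bigl((h_2+h_3)^2-h_1^2\bigr)}{4|\xi|}.
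\]
We replace $p_\mu(\eta)$ by $p(|s|/\mu)$. We replace $\Pi(\eta)$ by $\Pi(s\omega)$, which equals $\Pi(\xi)$ for both signs of $s$. In the last factor, which is smooth on the scale $\lambda$, we set $\eta=0$. The result is a summand as in Lemma~\ref{odd}, with $\Gamma$ independent of $\mu$. The error belongs to $(\theta+\mu/\lambda)(R/\mu)\cM_\theta$. For $\theta\approx1$ the whole symbol belongs to this class. By Lemma~\ref{odd}, \eqref{l1} and \eqref{gain},
\[
\Bigl\|\sum_{\mu\theta=1/R}T_{q_{\mu\theta}}(J)\Bigr\|_{\cL}\ls R^{-2}\|J\|_{L^1_R}.
\]
We integrate in time and sum in $R$ using \eqref{kato}. This completes \eqref{w2}.

Finally we arrange the frequency localization and the symmetry. We compose the decomposition on both sides with a slightly wider projection $P'$, for which $W=P'WP'$. Moving $P'$ inside the commutator adds $O(\|B_{\mu\theta}\|_{\cL})$ to $Z_{\mu\theta}$, which is estimated like $T'_\pm(f^\pm)$. Then we take skew-adjoint parts, using $[L,B]^*=[L,B^*]$.
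\end{proof}

\section{The parametrix construction}\label{s:par}

We now prove Proposition~\ref{linear}. We conjugate the operators in Proposition~\ref{struct} by the free flow, writing $B$ for $U^*BU$ and so on. Then $[L,B]$ becomes $\p_tB$. For dyadic $D$, let $W_D$, $B_D$ and $Z_D$ be the sums over the pairs with $\mu\theta^{3/2}\in[D,2D)$. Each $\theta$ occurs at most once in such a sum. Hence \eqref{w1} and \eqref{w2} give
\begin{equation}\label{dd}
\begin{gathered}
\p_tB_D=W_D-Z_D,\qquad D^{-1/2}\|W_D\|_{L^2\cL}+D^{1/2}\|B_D\|_{L^2\cL}\le\epsilon_D,\\
\|\epsilon_D\|_{\ell^2}+\sum_D\|Z_D\|_{L^1\cL}\ls\ve .
\end{gathered}
\end{equation}
Our parametrix is $U(t)O(t)$, where $O$ is the finite product of unitary operators
\[
O=\cdots e^{B_{2D}}\,e^{B_D}\,e^{B_{D/2}}\cdots .
\]
We denote its partial products by $O_{>d}$ and $O_{\le d}$.

\begin{lemma}\label{par}
We have
\[
\|W-\p_tO\,O^*\|_{L^1\cL}\ls\ve,\qquad\|O\|_{\cA}\ls1,\qquad\|O^*f\|_{\cN_0}\ls\|f\|_{\cN_0}.
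\]
\end{lemma}

\begin{proof}
We compute
\[
\p_tO\,O^*=\sum_D\int_0^1O_{>D}\,e^{\sigma B_D}(W_D-Z_D)\,e^{-\sigma B_D}O_{>D}^*\,d\sigma .
\]
By unitarity $\|O_{>D}e^{\sigma B_D}-1\|\le\sum_{D'\ge D}\|B_{D'}\|$. Hence the first norm in the lemma is bounded by
\[
\|W_*\|_{L^1\cL}+\sum_D\|Z_D\|_{L^1\cL}+2\sum_{D\le D'}(D/D')^{1/2}\epsilon_D\epsilon_{D'}\ls\ve .
\]
For any $d>0$, \eqref{dd} also shows that $\|O-O_{\le d}\|_{L^2\cL}\ls d^{-1/2}$, and that $\p_tO_{\le d}$ is the sum of an $O(d^{1/2})$ term in $L^2\cL$ and an $O(1)$ term in $L^1\cL$. Taking $d=\sigma^{-1}$ for a shift $\sigma$, we obtain the $\cA$ bound. For a $d$-atom $f=\p_tb+e$, the term $(O-O_{\le d})^*f$ is bounded in $L^1$, while
\[
O_{\le d}^*f=\p_t(O_{\le d}^*b)-(\p_tO_{\le d}^*)b+O_{\le d}^*e
\]
is a bounded multiple of a $d$-atom.
\end{proof}

Next we consider the dispersive properties of $UO$, starting with those of $U$. Let $P$ be a smooth projection to frequencies $|\xi|\approx\lambda$. For $\rho,\rho'\ge\lambda^{-1}$ we claim that
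\begin{equation}\label{disp}
\|1_{B(x,\rho)}\,U(t)U(t')^*P\,1_{B(x',\rho')}\|_{\cL}\ls\Bigl(\frac{\lambda\rho\rho'}{|t-t'|}\Bigr)^{3/2}.
\end{equation}
This is trivial if $\tau=|t-t'|\le\lambda^{-1}$. Otherwise we use the Lax parametrix \cite[Chapter 4]{So}. Modulo a negligible operator, the kernel is the periodization of an oscillatory integral with an amplitude of order zero and phase $(y-y')\cdot\xi-(t-t')\tilde h(t,t',y,\xi)$. Here $\tilde h$ is homogeneous of degree one and close to $|\xi|$. Stationary phase in the angular variables, followed by radial integration by parts, bounds the kernel by
\[
\lambda^4(\lambda\tau)^{-3/2}\la\lambda r\ra^{-N},
\]
where $r$ is the distance from $(y,y')$ to the set of null separated pairs. When either point is fixed, this set is a slightly deformed sphere. So the integral of the kernel over a ball of radius $\rho$, in either variable, is $O((\lambda\rho)^3(\lambda\tau)^{-3/2})$. Schur's test gives \eqref{disp}.

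\begin{lemma}\label{lossy}
Let $R\ge\lambda^{-1}$ and $K\ge2$, and let $I'\subset I$ be an interval with $|I'|\ls K\lambda R^2$. Then
\[
\|\tP_\lambda Uz\|_{L^2(I';L^2_R)}\ls\lambda^{1/2}R\,\log K\,\|z\|_{\cA(I')}.
\]
\end{lemma}

\begin{proof}
For constant $z$ the bound holds without the logarithm. This follows from \eqref{disp} and a $TT^*$ argument, since
\[
\int\min\{1,(\lambda R^2/|t|)^{3/2}\}\,dt\ls\lambda R^2 .
\]
In general, normalize $\|z\|_{\cA(I')}=1$, and let $z_k$ be the step function of averages of $z$ over $2^k$ equal subintervals. Then $\|z-z_k\|_{L^2}\ls(2^{-k}|I'|)^{1/2}$. So the values of $z_{k+1}-z_k$ have a bounded square sum, and each such difference contributes $O(\lambda^{1/2}R)$. We stop when $2^k\approx K$, at which point $z-z_k$ is $O(\lambda^{1/2}R)$ in $L^2L^2$.
\end{proof}

The last step removes the logarithm for $z=Oz_0$, and at the same time sums over $R$.

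\begin{lemma}\label{endpoint}
For all $z_0\in L^2$ we have $\|\tP_\lambda UOz_0\|_{L^2M}\ls\lambda^{1/2}\|z_0\|_{L^2}$.
\end{lemma}

\begin{proof}
By \eqref{bern} it suffices to consider $R\ge\lambda^{-1}$. For arbitrary measurable centers $x_R(t)$, define $V_R:L^2\to L^2L^2$ by
\[
V_Rz_0=\lambda^{-1/2}R^{-1}\,1_{B(x_R(t),R)}\,\tP_\lambda U(t)O(t)z_0 .
\]
By Schur's test it is enough to show that $\|V_RV_{R'}^*\|\ls(R/R')^\sigma$ for $R\le R'$, with some $\sigma>0$. As in \cite{KeT}, we take a Whitney decomposition of $I\times I$ into squares $I'\times I''$ whose side $\tau$ is comparable to their distance to the diagonal. For fixed $\tau$ the squares have bounded overlap in each variable. Set
\[
K=\frac\tau{\lambda R^2}\ \ge\ K'=\frac\tau{\lambda R'^2}.
\]
Since $\tau$ runs over a geometric sequence, it suffices to prove that
\begin{equation}\label{block}
\|1_{I'}V_RV_{R'}^*1_{I''}\|\ls\min\{K,K^{-1}\}^\sigma\min\{K',K'^{-1}\}^\sigma .
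\end{equation}
Unitarity and Lemmas~\ref{par} and \ref{lossy} give $\|1_{I'}V_R\|\ls\min\{K^{1/2},\log(2+K)\}$, and similarly for $R'$. This implies \eqref{block} if $K\le2$ or if $K'\le K^{-1/2}$. So let $K\ge2$ and $K^{-1/2}\le K'\le K$. We need to gain a power of $K$.

Let $I_*$ be the convex hull of $I'\cup I''$, fix $t_*\in I_*$, and set $\theta_*=K^{-1/100}$. We factor $O=O_{hi}O_{mid}O_{lo}$, where $O_{mid}$ contains the $O(\log K)$ factors with
\[
(K\tau)^{-1}<D\le K^2\tau^{-1}.
\]

{\bf The fast factor.} By \eqref{dd},
\[
\|O_{hi}-1\|_{L^2\cL}\ls K^{-1}\tau^{1/2}=K^{-1/2}\lambda^{1/2}R .
\]

{\bf The slow factor.} By unitarity $\|\p_tO_{lo}\|\le\sum\|\p_tB_{\mu\theta}\|$, where the sum is over the pairs with $\mu\theta^{3/2}\ls(K\tau)^{-1}$. For $\theta\ge\theta_*$ we use the second bound in \eqref{w3}, and for $\theta<\theta_*$ we use \eqref{w1} and \eqref{w2}. This gives
\[
\|O_{lo}-O_{lo}(t_*)\|_{\cA(I_*)}\ls\|\p_tO_{lo}\|_{L^1(I_*;\cL)}\ls K^{-1}\theta_*^{-3/2}+\theta_*^{1/5}\ls\theta_*^{1/5}.
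\]

{\bf The middle factor.} Let $O_\flat$ be obtained from $O_{mid}$ by deleting from the exponents all $B_{\mu\theta}$ with $\theta<\theta_*$. By Lemma~\ref{atoms}(a), $\|B_{\mu\theta}\|_{\cA}\ls\theta^{1/5}c_\mu+\|Z_{\mu\theta}\|_{L^1\cL}$. For fixed $\theta$, the sum of these norms over the middle range is $O(\theta^{1/5}\sqrt{\log K})$. Since $\cA$ is a Banach algebra,
\[
\|O_{mid}\|_{\cA}+\theta_*^{-1/5}\|O_{mid}-O_\flat\|_{\cA}\ls e^{C\sqrt{\log K}}.
\]
In the same way, the first bound in \eqref{w3} gives
\begin{equation}\label{flat}
\|UO_\flat U^*(t)\|_{L^2_\rho\to L^2_\rho}\le e^{C\sqrt{\log K}},\qquad\rho\ge(\lambda\theta_*)^{-1}.
\end{equation}

We now replace $O$ by $O_\flat O_{lo}(t_*)$ in both $1_{I'}V_R$ and $1_{I''}V_{R'}$. By the above bounds and Lemma~\ref{lossy}, this changes the left side of \eqref{block} by $O(K^{-1/600})$. The unitary factor $O_{lo}(t_*)$ cancels in the product. What remains has the operator valued kernel
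\[
\frac1{\lambda RR'}\,1_{B(x_R(t),R)}\tP_\lambda\,(UO_\flat U^*)(t)\;U(t)U(t')^*P\;(UO_\flat U^*)^*(t')\,\tP_\lambda1_{B(x_{R'}(t'),R')}.
\]
The projection $P$ could be inserted because of the frequency localization in Proposition~\ref{struct}.

Take $\rho=R/\theta_*$ and $\rho'=R'/\theta_*$. Let $\ell^1L^2$ be the space of functions whose $L^2$ norms on cubes of size $\rho'$ are summable; its dual is $L^2_{\rho'}$. By \eqref{flat} and duality, the factors to the right of $P$ map $L^2$ into $\ell^1L^2$. By \eqref{disp}, the operator $U(t)U(t')^*P$ maps $\ell^1L^2$ into $L^2_\rho$ with norm $O((\lambda\rho\rho'/\tau)^{3/2})$. By \eqref{flat}, the factors on the left map $L^2_\rho$ into $L^2$. Hence on $I'\times I''$ this kernel defines an operator of norm at most
\[
e^{C\sqrt{\log K}}\,\frac{\tau}{\lambda RR'}\Bigl(\frac{\lambda\rho\rho'}\tau\Bigr)^{3/2}=e^{C\sqrt{\log K}}\,\theta_*^{-3}(KK')^{-1/4}\ls K^{-1/20}.
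\]
This proves \eqref{block} with $\sigma=10^{-4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{linear}]
Write $v=UOz$, and let $f$ be the image under $U^*$ of the inhomogeneous term. In the conjugated notation the equation becomes
\[
\p_tz=O^*(W-\p_tO\,O^*)Oz+O^*f .
\]
Lemmas~\ref{par} and \ref{atoms}(a), together with Gronwall's inequality, give
\[
\|z\|_{\cA}+\|\p_tz\|_{\cN_0}\ls\|v(0)\|_{L^2}+\|f\|_{\cN_0}.
\]
Since $\|O\|_{\cA}\ls1$, this bounds $U^*v=Oz$ in $\cA$. By Lemma~\ref{endpoint} we can apply Lemma~\ref{atoms}(b) to the seminorms $|z_0|_t=\lambda^{-1/2}\|\tP_\lambda U(t)O(t)z_0\|_M$. As $v=\tP_\lambda UOz$, this bounds $\lambda^{-1/2}\|v\|_{L^2M}$, and the proof is complete.
\end{proof}

\end{document}
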